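\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OQ}{\overline{\Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbf{B}_2}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ra}{\rightarrow}

\begin{document}
\title{A Subquadratic Bound for Torsion on Elliptic Curves over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an elliptic curve over a number field of degree $d$ has $O_{\epsilon}(d^{12/7+\epsilon})$ rational torsion points, with an effective constant depending only on $\epsilon$. This proves the polynomial bounds conjecture. The proof compares two estimates for the N\'eron--Tate height of a Galois orbit on a modular curve. The upper bound comes from Kato's theorem and a sieve in the Hecke algebra. The lower bound comes from an interpolation determinant on the square of the curve.
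\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent
Let $F$ be a number field of degree $d$, and let $E_{/F}$ be an elliptic curve. How large can $E(F)[\tors]$ be in terms of $d$?

When $E$ has complex multiplication (CM), the answer is known. Silverberg \cite{Si88} bounded the order of a torsion point, and Bourdon--Clark \cite{BC20} computed the least degree over the CM field in which a point of given order appears. Clark--Pollack \cite{CP15} showed that $\#E(F)[\tors] \ll d \log\log d$ for $d \geq 3$, which is sharp by work of Breuer \cite{Br10}. Much of the interest of these results lies in the expectation that CM curves are close to extremal among all elliptic curves. This paper concerns the general case.

The following notation is in force throughout. Constants implied by $\ll$ and $O(\cdot)$ depend at most on the auxiliary parameters $\epsilon,\delta,\eta,\theta$, as does the meaning of ``$N$ is large''. We write $f \lesssim g$ if $f \ll N^{\epsilon} g$ for every $\epsilon > 0$, where $N$ is the level under discussion. The absolute logarithmic Weil height is denoted by $h$.

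\subsection{The Subquadratic Torsion Theorem}
After work of Mazur \cite{Ma77} and Kamienny \cite{Ka92} in small degree, Merel \cite{Me96} obtained uniform boundedness.

\begin{thm}[Merel]
The order of $E(F)[\tors]$ is bounded in terms of $[F:\Q]$ alone.
\end{thm}
\noindent
The explicit bounds of Merel, Oesterl\'e and Parent \cite{Pa99} are at least exponential in $d$, already for points of prime order. They rest on formal immersions, as does the recent proof in \cite{Ya26}. The \textbf{polynomial bounds conjecture} \cite[Conj. 1]{CCS13} predicts a bound polynomial in $d$. Such bounds have been obtained under restrictions on $E$: for integral $j$-invariant by Hindry--Silverman \cite{HS99}, for bounded Szpiro ratio by Petsche \cite{Pe06}, and for rational $j$-invariant by Clark--Pollack \cite{CP18} and Bourdon \cite{Bo26}. Our main result has no restriction.

\begin{thm}[Subquadratic Torsion Theorem]
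\label{MAIN}
For each $\epsilon > 0$ there is an effectively computable constant $C(\epsilon)$ such that every elliptic curve $E$ over every number field $F$ satisfies
\[ \# E(F)[\tors] \leq C(\epsilon)\, [F:\Q]^{12/7+\epsilon}. \]
\end{thm}
\noindent
In particular, every noncuspidal closed point of $X_1(N)_{/\Q}$ has degree $\gg N^{7/12-\epsilon}$. The CM case suggests that the correct exponent in Theorem \ref{MAIN} is $1$, and we do not reach this.

\subsection{The Small Trace Theorem}
Let $M,N \in \Z^+$ with $4 \mid N$ and $M^2 \mid N$. Let $B$ be a subgroup of $(\Z/N\Z)^{\times}$ containing
\[ B_0 = \{ b : b \equiv \pm 1 \bmod N/M\}. \]
Put $X = X_B = X_1(N)/B$, let $J$ be its Jacobian, and let $V$ be the degree of $j \colon X \ra X(1)$. Thus $V = \psi(N)\varphi(N)/\#B$, where $\psi(N) = N\prod_{p \mid N}(1+1/p)$. We write $h(x) = h(j(x))$, and we put $\xi = j^*(\infty)/V$. For divisors $D$ and $D'$ on $X_{/\OQ}$, let $\langle D,D' \rangle$ be the N\'eron--Tate pairing of $D - (\deg D)\xi$ with $D' - (\deg D')\xi$, and put $\|D\|^2 = \langle D,D\rangle$.

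A single point $x$ of large height has $\|x\|^2 \gg h(x)$ (Lemma \ref{POINTS}). For a point of low degree, most of this height cancels upon summing over conjugates.

\begin{thm}[Small Trace Theorem]
\label{TRACE}
Let $x \in X(\OQ)$ be neither a cusp nor a CM point, and suppose $[\Q(x):\Q] \leq N$ and $h(x) \geq \log N$. Let $D$ be the sum of the $m$ conjugates of $x$ over $\Q(\zeta_M)$. Then
\[ \|D\|^2 \lesssim \frac{m N^{4/3}}{V} \cdot m\, h(x). \]
\end{thm}

\subsection{The Disjoint Divisors Theorem}
The fibers of a map $X \ra \mathbb{P}^1$ of low degree would show the same cancellation. So we need an arithmetic counterpart to a lower bound on gonality.

\begin{thm}[Disjoint Divisors Theorem]
\label{DISJOINT}
Fix $\epsilon > 0$ and let $N$ be large. Let $k,m \in \Z^+$, let $h \geq N^{\epsilon}$, let
\[ mN^{4/3+\epsilon}/V \leq \rho \leq N^{-\epsilon}, \qquad r = \max(\rho,1/m), \]
and suppose $3km \leq rV$. Let $D_1,\ldots,D_k$ be pairwise disjoint reduced divisors of degree $m$ on $X_{/\OQ}$ such that for all $l$ and all $x \in D_l$ we have
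\[ h(x) \leq 2h, \qquad \|x\|^2 \geq h/8, \qquad \|D_l\|^2 \leq \rho m h. \]
Then $kh \ll V m r^2 \log N$.
\end{thm}
\noindent
We will take the $D_l$ to be translates of one Galois orbit under automorphisms of $X$. Our argument needs both the factor $k$ and the factor $r^2$ to get an exponent below $2$.

\subsection{The Diagonal Theorem}
The geometric input to Theorem \ref{DISJOINT} is the following. Let $\Delta \subset X \times X$ be the diagonal, and let $\mathcal{F}$ be the sum of one fiber of each projection.

\begin{thm}[Diagonal Theorem]
\label{NEF}
For large $N$ there is a positive $\Theta \lesssim N^{4/3}$ such that $\Theta \mathcal{F} - \Delta$ is nef.
\end{thm}

\subsection{Origins of the Methods}
The use of rank zero quotients of $J$ goes back to Mazur, Kamienny and Merel. Parent \cite{Pa18} combined them with Mumford's formula \cite{Mu65} to bound heights of quadratic points. Generating series of height pairings come from Gross--Zagier \cite{GZ86}, and Bruin \cite{Br12} bounded Green functions of modular curves using the spectral gap. Our \S 3 starts from the argument of \cite{HS99}, and Lemma \ref{TREE} uses an idea of Elkies \cite{El04}. The potential in \S 5 modifies that of Hwang--To \cite{HT12}, which Bakker--Tsimerman \cite{BT16} applied to modular curves; the comparison of metrics there is due to Brooks \cite{Br99}. Sections vanishing along $\Delta$ are the tool of Vojta \cite{Vo91}, and we handle them with interpolation determinants in the manner of Laurent \cite{La94}.

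\section{Preliminaries}

\subsection{Foundations}
The symbol $\sum_v$ denotes a sum over the places of a sufficiently large number field $L$, with weights $n_v = [L_v:\Q_v]/[L:\Q]$. Each $|\cdot|_v$ extends a standard absolute value of $\Q$. We put $h_v(x) = \log^+ |j(x)|_v$, so $h(x) = \sum_v h_v(x)$; cusps have height $0$. A term $O_v(1)$ is bounded, and is zero for finite $v$. If $E \ra E'$ is an isogeny of degree $n$, then by \cite{Pz19}
\begin{equation}
\label{ISOG}
|h(j(E)) - h(j(E'))| \ll \log 2n.
\end{equation}

Let $X$ be a modular curve, viewed as a complex or Berkovich analytic curve at $v$. For finite $v$, Tate uniformization shows that $\{|j|_v > 1\}$ is a disjoint union of open unit discs, one for each cusp. The coordinate is $z = q^{1/w}$, where $w$ is the width of the cusp. Every point above the Gauss point of the $j$-line is the boundary of such a disc. For infinite $v$ we use the discs above $\{\operatorname{Im} \tau > 2\}$, with coordinate $z = (e^{4\pi}q)^{1/w}$. We call all of these \textbf{cusp discs}. On a cusp disc we have $h_v = -w \log |z|_v + O_v(1)$, and elsewhere $h_v = O_v(1)$.

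\subsection{Green Functions}
For finite $v$, let $\nu_v$ be the unit mass at the Gauss point of the $j$-line. For infinite $v$, let $\nu_v$ be a fixed smooth probability measure on $\{|j-2| \leq 1\}$, invariant under complex conjugation. On a modular curve of degree $V$ over the $j$-line, put $\mu_v = j^*\nu_v/V$. Let $g_v(x,y)$ be the symmetric Green function of $\mu_v$ \cite{Th05}, \cite{Zh93}. It has singularity $-\log|z(x)-z(y)|_v$ in a local coordinate $z$, and $\int g_v(x,\cdot)\, d\mu_v = 0$. If $\pi \colon X \ra X'$ is a map over the $j$-line, then comparing Laplacians and means gives
\begin{equation}
\label{PUSH}
g_v(\pi x,y') = \sum_{y \in \pi^* y'} g_v(x,y).
\end{equation}

We metrize $\mathcal{O}(\Delta)$ by $\|1\|_v = e^{-g_v}$, and each $\mathcal{O}(y)$ by restriction. Let $(x \cdot y)$ be the arithmetic degree of $\mathcal{O}(y)|_x$. For $x \neq y$ this is $\sum_v g_v(x,y)$. On divisors of degree $0$, this pairing is minus the N\'eron--Tate pairing, by the theorem of N\'eron and Faltings--Hriljac. By (\ref{PUSH}) we have $(x \cdot \xi) = (h(x)+O(1))/V$. This gives \textbf{Mumford's formula}, valid also when $x = y$:
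\begin{equation}
\label{MUMFORD}
\langle x,y \rangle = -(x \cdot y) + \frac{h(x)+h(y)+O(1)}{V}.
\end{equation}
By the Manin--Drinfeld theorem, $\|c\| = 0$ for every cusp $c$.

\begin{prop}
\label{KAPPA}
On $X_B$, put $\kappa_v = -\inf g_v \geq 0$. Then $\sum_v \kappa_v \ll (\log N)/V$.
\end{prop}
\begin{proof}
By (\ref{PUSH}) it suffices to treat $X(N)$, for which $V \asymp N^3$. The function $g_v(x,\cdot)$ is superharmonic off $\supp \mu_v$. By the minimum principle in each variable, it suffices to bound $g_v(x,y)$ for $x,y \in \supp \mu_v$. \\
Case 1 ($v$ infinite): Let $p_t$ be the heat kernel of $\Gamma(N) \backslash \HH$, let $A = \pi V/3$ be the area, and put $G = 2\pi \int_0^{\infty} (p_t - 1/A)\, dt$. On $\supp \mu_v$ we have $p_1(x,x) \ll 1$, by comparison with level one. Selberg's bound $\lambda_1 \geq 3/16$ \cite{Se65} then gives $|p_t(x,y) - 1/A| \ll e^{-3t/16}$ for $t \geq 1$. Using $p_t > 0$ for $t \leq 6 \log A$, we get $G(x,y) \geq -O((\log N)/V)$. Now
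\[ g_v(x,y) = G(x,y) - G(x,\mu_v) - G(\mu_v,y) + G(\mu_v,\mu_v). \]
Each of the last three terms is $1/V$ times its analogue at level one, and so is $O(1/V)$. \\
Case 2 ($v$ finite): The point $x$ is the boundary of the disc of some cusp $c$. The function $g_v(\cdot,y)$ is harmonic, hence constant, on this disc. So $g_v(x,y) = g_v(c,y)$.

We compute this with the Siegel functions $U_a$, for $0 \neq a \in (\Z/N\Z)^2$ \cite[Ch. 2]{KL81}. The cusps $c'$ correspond to the surjections $\lambda_{c'} \colon (\Z/N\Z)^2 \ra \Z/N\Z$, up to sign. The order of $U_a$ at $c'$ is $\frac{N}{2}\BB(\lambda_{c'}(a)/N)$, where $\BB(t) = \sum_{n \neq 0} e^{2\pi i nt}/(2\pi^2n^2)$. Put
\[ \alpha(a) = \frac{4\pi^2}{N^3} \sum_{l \geq 1, \ (l,N) = 1} \frac{\mu(l)}{l^2} \cos \frac{2\pi \bar{l} \lambda_c(a)}{N}, \]
where $\mu$ is the M\"obius function and $l \bar{l} \equiv 1 \pmod N$. Then $\alpha(a) \ll N^{-3}$. By orthogonality of characters and M\"obius inversion,
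\[ \sum_{a \in (\Z/N\Z)^2} \alpha(a) \frac{N}{2} \BB\Big(\frac{\lambda_{c'}(a)}{N}\Big) = \sum_{\substack{l \geq 1, \ n \neq 0 \\ ln\lambda_{c'} = \lambda_c}} \frac{\mu(l)}{(ln)^2} = \begin{cases} 1 & c' = c \\ 0 & c' \neq c. \end{cases} \]
The term $a = 0$ does not depend on $c'$. Comparing degrees gives $\sum_{a \neq 0} \alpha(a) \operatorname{div} U_a = c - \xi$. So on $\supp \mu_v$, where $g_v(\xi,\cdot) = 0$, the functions $g_v(c,\cdot)$ and $-\sum_{a \neq 0} \alpha(a) \log |U_a|_v$ differ by a constant.

At the boundary of the disc of $c'$, the $q$-product for $U_a$ gives $|U_a|_v = 1$ if $\lambda_{c'}(a) \neq 0$. For the other $a$ it gives the numbers $|1-\zeta|_v$, where $\zeta^N = 1 \neq \zeta$, and their product is $|N|_v$. As $g_v(c,\cdot)$ has mean zero, we get $|g_v(c,y)| \ll N^{-3} \log |N|_v^{-1}$. Now sum over $v$.
\end{proof}

\begin{lemma}
\label{SCHWARZ}
a) Let $\{|z|_v < 1\}$ be an open disc in $X$ that is disjoint from $\supp \mu_v$. At points with coordinates $z,z'$ we have $g_v \geq -\log|z-z'|_v - \kappa_v$ for finite $v$, and $g_v \geq -\log |(z-z')/(1-\bar{z}z')| - \kappa_v$ for infinite $v$. \\
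b) Let $s$ be a section of $\mathcal{O}(D)$ that vanishes on an effective divisor $Z$. Then, as a section of $\mathcal{O}(D-Z)$, its sup norm at $v$ is at most $e^{\kappa_v \deg D} \sup \|s\|_v$.
\end{lemma}
\begin{proof}
a) The nonnegative function $g_v(x,\cdot) + \kappa_v$ dominates the Green function of the disc. \\
b) We have $\log \|s\|_v = \int \log \|s\|_v \, d\mu_v - \sum_{y \in \operatorname{div} s} g_v(y,\cdot)$. Remove the terms coming from $Z$, and bound each remaining term by $\kappa_v$.
\end{proof}

\subsection{Heights of Points}

\begin{lemma}
\label{POINTS}
a) If $N$ is large and $x \in X_B(\OQ)$ has $h(x) \geq N^{1/3}$, then $\|x\|^2 \geq h(x)/8$. \\
b) There are infinitely many $y \in X_B(\OQ)$ with $h(y) \ll \log N$ and $-(y \cdot y) \leq O(\log N)$.
\end{lemma}
\begin{proof}
a) Put $h = h(x)$, and consider $\pi \colon X_B \ra X_0(4)$. The target has genus $0$, degree $6$ over the $j$-line, three cusps and no elliptic points. So (\ref{PUSH}) and (\ref{MUMFORD}) give
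\[ -(x \cdot x) = \sum_{x' \neq x, \ \pi x' = \pi x} (x \cdot x') - \frac{h}{3} + O(1). \]
Let $\sum_v'$ run over the places at which $x$ lies in a cusp disc. At such a place, let $w_v$ be the width of the cusp and $w_v'$ the width of its image. On the disc $\pi$ is $z \mapsto z^s$, with $s = w_v/w_v'$. We apply Lemma \ref{SCHWARZ}a) to the points $z$ and $\zeta z$, for $\zeta^s = 1 \neq \zeta$. We have $\prod (1-\zeta) = s$, and $\prod |1-\zeta |z|^2| \geq 1$ for infinite $v$. With Proposition \ref{KAPPA}, this gives
\[ \sum_{x'} (x \cdot x') \geq \sideset{}{'}\sum_v \frac{h_v(x)}{w_v'} - \sideset{}{'}\sum_v \frac{h_v(x)}{w_v} - O(\log N). \]
The first sum on the right is a Weil height of $\pi x$ for the reduced cuspidal divisor, so it equals $h/2+O(1)$. By Lemma \ref{SCHWARZ}a), the second is at most $\sum_c ((x \cdot c) + \sum_v \kappa_v) + O(1)$, where $c$ runs over the cusps. Here $(x \cdot c) = (h+O(1))/V$. The number of cusps is $\lesssim V/\sqrt{N}$, since this holds for $X_0(N)$. Thus $-(x \cdot x) \geq (1/6 - o(1))h$, and we apply (\ref{MUMFORD}). \\
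b) Take $y$ above $j_0 = \zeta/(6N)$, with $\zeta$ any root of unity. The covering $j$ splits over the open disc of radius $r_v$ about $j_0$, where $r_v$ is as follows. \\
$\bullet$ For infinite $v$, take $r_v = 1/(6N)$. \\
$\bullet$ For $v \mid 6N$, take $r_v = |N|_v^2$. Here $|j_0|_v > 1$, and $q^{1/N}$ is analytic on the disc. \\
$\bullet$ For the other $v$, take $r_v = |j_0 - 1728|_v$. The Weierstrass equation with $a_4 = -3j(j-1728)$ and $a_6 = -2j(j-1728)^2$ has good and constant reduction on the disc after a constant rescaling. So its $N$-torsion is constant. \\
Lemma \ref{SCHWARZ}a) gives $-(y \cdot y) \leq \sum_v (\kappa_v - \log r_v) \leq O(\log N)$.
\end{proof}

\section{Large Torsion Forces Large Height}

\begin{prop}
\label{HEIGHT}
Suppose $E(F)$ has a subgroup $A \cong \Z/M\Z \times \Z/n\Z$, with $M \mid n$. Put $N = Mn$ and $d = [F:\Q]$. If $N$ is large and $d \leq N^{2/3}$, then $j(E)$ is not an algebraic integer, and
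\[ h(j(E)) \gg \frac{N^2}{Md}. \]
\end{prop}
\begin{proof}
Write $h = h(j(E)) = \sum_v h_v$, the sum being over the places of $F$. \\
Step 1: Let $\lambda_v$ be the N\'eron local heights on $E$. We use two standard facts \cite{HS99}, \cite{Pe06}. First, every finite set $Z \subset E(F)$ satisfies
\[ \sum_{P \neq Q \in Z} \lambda_v(P-Q) \geq -\#Z \Big( \frac{h_v}{12} + O_v(1) \log (2\#Z) \Big). \]
Second, let $\iota_v$ be $1$ for infinite $v$ and $0$ for finite $v$. For each $v$, the group $E(F)$ can be partitioned into $24^2$ sets, within each of which $\lambda_v(P-Q) \gg h_v + \iota_v$.

Given a place $v$, let $Z$ be the largest intersection of $A$ with one of these sets. The local heights of a nonzero torsion point sum to zero, so
\begin{equation}
\label{ONEPLACE}
n_v(h_v + \iota_v) N \ll h + \log N.
\end{equation}
Let $h_{\infty}$ be the contribution of the infinite places to $h$. Summing (\ref{ONEPLACE}) over these places gives $h_{\infty} + 1 \ll N^{-1/3}(h + \log N)$. Hence $h \gg N^{1/3}$ and $h_{\infty} + 1 \ll N^{-1/3}h$. \\
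Step 2: Let $P \in A$ have order $n$. For squarefree $e \mid n$, let $E_e$ be the quotient of $E$ by $\langle (n/e)P \rangle$. Put
\[ \phi_v = \sum_{e \mid n} \frac{\mu(e)}{e} \log^+|j(E_e)|_v. \]
By (\ref{ISOG}), $\sum_v \phi_v = h \varphi(n)/n + O(\log^2 N)$. For infinite $v$ we have $\log^+|j(E_e)|_v \ll e(h_v+1)$, so these places contribute $\lesssim N^{-1/3}h$. Therefore $\phi_v \neq 0$ for some finite $v$, and in particular $h_v > 0$.

At this place $E$ becomes a Tate curve over an extension of degree at most $2$. For $p \mid n$, put $f_p = p$ if $(n/p)P$ is represented by a root of unity, and $f_p = 1$ otherwise. Then $\phi_v = h_v \prod_{p \mid n} (1 - f_p^2/p^2)$, so every $f_p$ is $1$. Thus $P$ has order $n$ in the component group, and $n \mid 2 \operatorname{ord}_v(j(E))$. This gives $n_vh_v \gg n/d$, and (\ref{ONEPLACE}) gives $h \gg Nn/d$.
\end{proof}

\section{Proof of the Small Trace Theorem}

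\subsection{Hecke Operators}
The curve $X$ carries the $\Q$-rational correspondences $\langle a \rangle (E,P) = (E,aP)$ and $T_n(E,P) = \sum_C (E/C,P)$, where $C$ runs over the subgroups of order $n$ with $C \cap \langle P \rangle = 0$. Let $\Fr_n$ be the automorphism $\zeta_M \mapsto \zeta_M^n$. On divisors defined over $\Q(\zeta_M)$, and on $\mathcal{H} = J(\Q(\zeta_M)) \otimes \R$, we define
\[ t_n = T_n \Fr_n^{-1} \quad \text{for } (n,M) = 1, \qquad s_a = \langle a \rangle \Fr_a^{-2} \quad \text{for } (a,N) = 1. \]
These operators commute, the $s_a$ are isometries of $\mathcal{H}$, and $\|t_n\| \leq \sigma(n) = \sum_{e \mid n} e$. For primes $\ell \nmid N$, the usual relations give
\begin{equation}
\label{HECKE}
t_{\ell}t_n = t_{\ell n} + \ell s_{\ell} t_{n/\ell}, \qquad t_{\ell}^* = s_{\ell}^{-1}t_{\ell},
\end{equation}
with $t_{n/\ell} = 0$ if $\ell \nmid n$. So $t_n$ is a normal operator when $(n,N) = 1$.

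Since $M^2 \mid N$, a matrix computation shows that $\tau \mapsto \tau + 1/M$ normalizes the congruence subgroup defining $X_{B_0}$. So if $\sum a_nq^n$ is a weight $2$ cusp form on $X$ and $\chi$ is any function on $\Z/M\Z$, then $\sum \chi(n)a_nq^n \in S_2(\Gamma_1(N))$.

\begin{lemma}
\label{KATO}
a) For $z,z' \in \mathcal{H}$ we have $\sum_{(n,M)=1} \langle t_nz',z \rangle q^n \in S_2(\Gamma_1(N))$. \\
b) Every system of eigenvalues of $(t_n)_{(n,N)=1}$ on $\mathcal{H} \otimes \C$ is that of a weight $2$ newform $f$ of level dividing $N$ such that $L(f,1) = 0$.
\end{lemma}
\begin{proof}
a) By the duality between cusp forms and the Hecke algebra, $\sum_n \langle T_n \Fr_c^{-1}z',z \rangle q^n$ is a cusp form on $X$ for each $c \in (\Z/M\Z)^{\times}$. Keep the terms with $n \equiv c \pmod M$, and sum over $c$. \\
b) Let $J'$ be the Weil restriction of $J$ from $\Q(\zeta_M)$ to $\Q$, so $\mathcal{H} = J'(\Q) \otimes \R$. By Eichler--Shimura \cite[Ch. 9]{DS05}, the Tate module of $J'$ becomes, after extension of scalars, a sum of representations $\rho_{f_0} \otimes \chi^{-1}$. On such a summand $T_n$ acts by $a_n(f_0)$, and the endomorphism of $J'$ inducing $\Fr_n$ acts by $\chi(n)$. Thus $t_n$ acts by $a_n(f)$, where $f$ is the newform attached to $f_0 \otimes \chi^{-1}$, and the summand is $\rho_f$. The level of $f$ divides $N$ by the remark above.

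By Faltings' isogeny theorem, the factor of $J'$ cut out by these eigenvalues is isogenous to a power of the abelian variety $A_f$. Kato \cite[Cor. 14.3]{Ka04} proved that $A_f(\Q)$ is finite if $L(A_f,1) \neq 0$. By Shimura \cite{Sh77}, this nonvanishing holds if $L(f,1) \neq 0$.
\end{proof}

\subsection{Isogenies Between Conjugates}
Let $x$ be as in Theorem \ref{TRACE}. Call an elliptic curve over $\OQ$ a \textbf{conjugate} if its $j$-invariant is conjugate to $j(x)$ over $\Q$. If $S$ is a set of $O(\log N)$ primes, then the number of integers up to $Y$ composed of primes in $S$ is at most
\begin{equation}
\label{RANKIN}
Y^{\epsilon} \prod_{p \in S} (1-p^{-\epsilon})^{-1} \ll (NY)^{\epsilon}.
\end{equation}

\begin{lemma}
\label{TREE}
There is a set $S$ of $O(\log N)$ primes, containing all $p \mid N$ and all $p \leq \log N$, such that for every conjugate $E$: \\
a) If $C \subset E$ has order prime to $S$ and $E/C$ is a conjugate, then $C = E[b]$ for some $b \in \Z^+$. \\
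b) The number of subgroups $C \subset E$ of order at most $Y$ such that $E/C$ is a conjugate is $\ll (NY)^{\epsilon} Y^{1/2}$.
\end{lemma}
\begin{proof}
a) Isogeny of degree prime to $S$ is a Galois-invariant equivalence relation on the conjugates, so its classes have equal size. Suppose that two distinct conjugates are equivalent. As they do not have CM, every isogeny between them is a multiple of a single cyclic one. Adding to $S$ a prime factor of its degree separates them, and so at least halves the size of the classes. After $O(\log N)$ steps the classes are singletons. \\
b) For each prime $\ell$, the conjugates isogenous to $E$ give a finite set of vertices in the $\ell$-isogeny tree. The Galois stabilizer of the isogeny class acts on the tree and is transitive on this set. So the vertices are equidistant from a center, which is a vertex or the midpoint of an edge. A path of length $k$ between two of them begins with $\lceil k/2 \rceil$ steps that are determined by the center. Hence at most $\ell^{k/2}$ of them lie at distance $k$ from $E$.

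By part a), a conjugate isogenous to $E$ is determined by its vertices for $\ell \in S$. So at most $\sqrt{s}$ conjugates are reached by a cyclic isogeny whose degree has $S$-part $s$. Each accounts for at most $\sqrt{Y/s}$ subgroups $C$. Sum over $s$, using (\ref{RANKIN}).
\end{proof}

\subsection{Bounds for Hecke Translates}
Let $z \in \mathcal{H}$ be the class of $D - m\xi$, and put
\[ \Lambda = m^2h(x)/V, \qquad b(n,a) = \langle t_ns_az,z \rangle. \]
Since $D$ is a single Galois orbit, we may write $t_ns_aD = e(n,a)D + D'$, with $D'$ effective and disjoint from $D$. We apply (\ref{MUMFORD}), (\ref{ISOG}) and Proposition \ref{KAPPA} to the pairs in $D' \times D$, of which there are at most $\sigma(n)m^2$. This gives the \textbf{one-sided bound}
\begin{equation}
\label{ONESIDED}
b(n,a) \leq u(n,a) := e(n,a)\|z\|^2 + C \Lambda \sigma(n) \log 2n,
\end{equation}
with $C$ absolute. By Lemma \ref{TREE}a), if $n$ is prime to $S$ then $e(n,a) \leq 1$, and $e(n,a) = 0$ unless $n$ is a square. So for any set $I$ of primes $p \leq Y \leq N$ outside $S$, (\ref{HECKE}) and (\ref{ONESIDED}) give
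\begin{equation}
\label{VARIANCE}
\Big\| \sum_{p \in I} \frac{t_pz}{p} \Big\|^2 \leq \|z\|^2 \sum_{p \in I} \frac{p+1}{p^2} + O(\Lambda Y^2 \log N).
\end{equation}
Modularity turns (\ref{ONESIDED}) into a two-sided bound on average. Fix $0 < \eta < 1/12$, and put $Y_0 = N^{1+\eta}$ and $Z = N^{1/3}$.

\begin{lemma}
\label{TAIL}
For every $a$ prime to $N$ we have
\[ \sum_{\substack{Z^2 < n \leq 2Y_0Z \\ (n,M) = 1}} \frac{|b(n,a)|}{n} \lesssim \Lambda N^{4/3+2\eta} + N^{-1/8}\|z\|^2. \]
\end{lemma}
\begin{proof}
By Lemma \ref{KATO}a), $f = \sum b(n,a)q^n$ is a cusp form on $\Gamma_1(N)$, and hence so is $f^*(\tau) = f(-1/(N\tau))/(N\tau^2)$. From $|b(n,a)| \leq \sigma(n)\|z\|^2$ we get $f^*(\tau) \ll N^2\|z\|^2$ on the line $\operatorname{Im} \tau = 1$. By the Schwarz lemma, $f^*(iy) \ll N^2e^{-2\pi y}\|z\|^2$ for $y \geq 1$. Therefore
\[ \sum_n b(n,a) e^{-n/Y} \ll \|z\|^2 \qquad \text{for } Y_0 \leq Y \leq N^2. \]
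Since $|b| \leq 2u - b$, Lemma \ref{TREE}b) gives, for these $Y$,
\[ \sum_{n \leq Y} |b(n,a)| \ll \sum_n (2u(n,a) - b(n,a))e^{-n/Y} \lesssim \Lambda Y^2 + Y^{1/2}\|z\|^2. \]
Now sum over dyadic ranges of $n$, taking $Y = Y_0$ for the ranges below $Y_0$.
\end{proof}

\subsection{The Sieve}
We now prove Theorem \ref{TRACE}. For bounded $N$ it follows from the comparison of heights on a fixed curve. So let $N$ be large, and suppose for a contradiction that $\|z\|^2 \geq \Lambda N^{4/3+3\eta}$. From here on, $n$ runs over integers prime to $S$, and $\ell$ over primes $\ell \leq Z$ outside $S$. \\
Step 1: Fix a smooth function $W$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We claim that
\[ \mathcal{A} = \sum_n \frac{t_n}{n} W(n/Y_0) \]
has operator norm $\lesssim N^{-\eta/2}$ on $\mathcal{H}$. Let $f$ be as in Lemma \ref{KATO}b), and write $\prod_{p \in S} L_p(f,s)^{-1} = \sum c_e e^{-s}$. For $e \leq 2Y_0$ we have $c_e \lesssim \sqrt{e}$. The corresponding eigenvalue of $\mathcal{A}$ is
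\[ \sum_{e \leq 2Y_0} \frac{c_e}{e} \cdot \frac{1}{2\pi i} \int_{(2)} L(f,1+s) \widetilde{W}(s) (Y_0/e)^s \, ds, \]
where $\widetilde{W}$ is the Mellin transform. Move the contour to $\operatorname{Re} s = -1/2$. There is no residue, because $L(f,1) = 0$. By the convexity bound, the integral is $\lesssim (Ne/Y_0)^{1/2}$. The claim follows from (\ref{RANKIN}), since $\mathcal{A}$ is normal. \\
Step 2: Put $\mathcal{P} = 1 - \sum_{\ell} (t_{\ell} - s_{\ell})/\ell$. By (\ref{VARIANCE}) we have $\|\mathcal{P}z\| \lesssim \|z\|$, so Step 1 gives $\langle \mathcal{A}\mathcal{P}z,z \rangle = o(\|z\|^2)$. By (\ref{HECKE}),
\[ \mathcal{A}\mathcal{P} = \sum_n \frac{t_n}{n} \Big( W\Big(\frac{n}{Y_0}\Big) - \sum_{\ell \mid n} W\Big(\frac{n}{\ell Y_0}\Big) \Big) + \sum_{\ell} \frac{s_{\ell}}{\ell} \sum_n \frac{t_n}{n} \Big( W\Big(\frac{n}{Y_0}\Big) - W\Big(\frac{\ell n}{Y_0}\Big) \Big). \]
By Lemma \ref{TAIL}, the terms with $n > Z^2$ contribute $o(\|z\|^2)$. For $n \leq Z^2$, every value of $W$ above is $1$. So if $\omega(n)$ is the number of $\ell$ dividing $n$, then
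\[ \sum_{n \leq Z^2} (1 - \omega(n)) \frac{b(n,1)}{n} = o(\|z\|^2). \]
Step 3: The integers $n \leq Z^2$ with $\omega(n) = 0$ are $1$ and the primes in $I = (Z,Z^2] \setminus S$. For all other $n$ we have $1 - \omega(n) \leq 0$. By (\ref{ONESIDED}), their total contribution is at least
\[ -\|z\|^2 \sum_{k > \log N} \frac{\omega(k)}{k^2} - O(\Lambda N) = -o(\|z\|^2). \]
Thus $z' = \sum_{p \in I} t_pz/p$ satisfies $\langle z',z \rangle \leq -(1-o(1))\|z\|^2$. On the other hand, (\ref{VARIANCE}) with $Y = Z^2$ and Mertens' theorem give $\|z'\|^2 \leq (\log 2 + o(1))\|z\|^2$. Since $\log 2 < 1$, this contradicts the Cauchy--Schwarz inequality. \qed

\section{Proof of the Diagonal Theorem}
\noindent
The pullback of $\Theta\mathcal{F} - \Delta$ from $X_B^2$ to $X_1(N)^2$ is the sum of the translates of $\Theta\mathcal{F} - \Delta$ by $1 \times \langle b \rangle$, for $b \in B/\{\pm 1\}$. So in this section we take $X = X_1(N)_{/\C}$ and $\Gamma = \Gamma_1(N)$.

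\subsection{Counting Matrices}
Let $\mathcal{L}$ be the lattice of integer matrices congruent to $\left(\begin{smallmatrix} 0 & * \\ 0 & 0 \end{smallmatrix}\right)$ modulo $N$, and let $|\cdot|_2$ be the Euclidean norm on matrices. For $\tau = gi \in \HH$, with $g \in \SL_2(\R)$, put
\[ y(\tau) = \max_{\nu} |g^{-1}\nu g|_2^{-1}, \]
where $\nu$ runs over the nonzero nilpotent elements of $\mathcal{L}$. This is the largest imaginary part of $\tau$ in a coordinate that puts a cusp at $\infty$ with width one. If $\nu$ and $\nu'$ have different kernels, then $\tr(\nu\nu')$ is a nonzero multiple of $N$. So for $y_1 > N^{-1/2}$, the horoballs making up $\{y \geq y_1\}$ are at mutual distance at least $\log(Ny_1^2)$.

\begin{lemma}
\label{COUNT}
Let $\tau = gi$ and $\tau' = g'i$, and put $y = y(\tau)$, $y' = y(\tau')$ and $Q = N^{2/3}/3$. Then
\[ \#\{\gamma \in \Gamma : |g^{-1}\gamma g'|_2 \leq Q\} \lesssim 1 + N\sqrt{yy'}. \]
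\end{lemma}
\begin{proof}
Write $|A| = |g^{-1}Ag'|_2$. Moving $\tau'$ by $\Gamma$, we may assume that $|1| \leq Q$. Each matrix $A = \gamma - 1$ to be counted lies in $\mathcal{L}$ and satisfies
\begin{equation}
\label{QUADRIC}
|A| \leq 2Q, \qquad \det A + \tr A = 0.
\end{equation}
Let $U$ be the $\Q$-span of these matrices. \\
Step 1: Put $\beta(A,A') = \det(A+A') - \det A - \det A'$, so $|\beta(A,A')| \leq |A||A'|$. On $\mathcal{L}$ the form $\beta/N$ is integral. Modulo $N$ it depends only on the two coordinates $A_{12}$ and $A_{21}/N$. So every $3 \times 3$ determinant of values $\beta(A_i,A_j')$ is divisible by $N^4$. For our matrices it is at most $6(4Q^2)^3 < N^4$ in absolute value. Thus $\beta|_U$ has rank at most $2$. \\
Step 2: We claim that $|A_0| \geq (yy')^{-1/2}$ for every $A_0 \in \mathcal{L}$ of rank one. Write $A_0 = k\, v\, v'^{\perp}$, where $v,v' \in \Z^2$ are primitive columns and $v'^{\perp} = (-v_2',v_1')$. The congruences defining $\mathcal{L}$ give $N \mid kv_2$ and $N \mid kv_2'$. So the nilpotent matrices $\nu = kvv^{\perp}$ and $\nu' = kv'v'^{\perp}$ lie in $\mathcal{L}$. The claim follows from $|A_0|^2 = |g^{-1}\nu g|_2\, |g'^{-1}\nu'g'|_2$. \\
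Step 3: Suppose $\beta|_U$ is degenerate. If its radical had dimension $2$, then $U$ would be totally isotropic. By (\ref{QUADRIC}) it would be a plane of nilpotent matrices, and no such plane exists. So the radical is spanned by a primitive $A_0 \in \mathcal{L}$ of rank one, and $s = \dim U - 1 \leq 2$. On $(\mathcal{L} \cap U)/\Z A_0$ the Gram determinant of $\beta$ is a nonzero multiple of $N^s$. Hence $\mathcal{L} \cap U$ has covolume at least $|A_0|N^{s/2}$. Its vectors of length at most $2Q$ span $U$, so their number is
\[ \ll \frac{Q^{s+1}}{N^{s/2}|A_0|} \ll N\sqrt{yy'}. \]
Step 4: Suppose $\beta|_U$ is nondegenerate. If $\dim U \leq 1$, then (\ref{QUADRIC}) has at most two solutions in $U$. Otherwise choose a basis $A_1,A_2$ of $U$ from our matrices. In the integer coordinates $\beta(A,A_1)$ and $\beta(A,A_2)$, equation (\ref{QUADRIC}) defines a conic with nondegenerate quadratic part. Its coefficients and the coordinates have size $N^{O(1)}$. If the conic is smooth, completing the square gives a norm equation in a quadratic algebra with nonzero right side. This has $\lesssim 1$ such solutions by the divisor bound. Otherwise the conic is a pair of lines with isotropic directions, and by Step 2 each contains $\ll 1 + Q\sqrt{yy'}$ of our matrices.
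\end{proof}

\subsection{Counting Paths}
Let $ds_X$ be the hyperbolic metric of the compact curve $X$, and let $ds_Y$ be that of $\Gamma \backslash \HH$. The Schwarz lemma gives $ds_X \leq ds_Y$. Areas, distances and $L^2$ norms on $X$ refer to $ds_X$; the area of $X$ is $\asymp N^2$. Let $n_R(x,x')$ be the number of homotopy classes of paths in $X$ from $x$ to $x'$ that contain a path of length at most $R$. Put
\[ \phi = (1 + N\min(y,1))^{1/2}. \]
There are $\lesssim N$ cusps. By unfolding, each contributes $O(N \log N)$ to the integral of $\phi^2$ over $\{y \geq 1/N\}$. Hence $\|\phi\|_2^2 \lesssim N^2$.

\begin{lemma}
\label{PATHS}
Fix $0 < \theta < 1$. There is $R = \frac{4\theta}{3}\log N - O(1)$ with the following properties. \\
a) For every $R' \geq R$ there is a function $\phi_{R'}$ with $\|\phi_{R'}\|_2 \leq \|\phi\|_2$ and
\[ n_{R'}(x,x') \lesssim e^{R'-R} \phi_{R'}(x)\phi(x'). \]
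b) For $R_1 = 20 \log N$ we have $n_{R_1+1}(x,x') \ll e^{R_1}/N^2$.
\end{lemma}
\begin{proof}
Step 1: Choose $0 < y_1 \leq 1$, then $s > 0$, and then $0 < y_0 < y_1$, so that $2\pi/\sinh(2\pi(y+s))$ is larger than $\theta/y$ at $y_1$ and smaller than $\theta/y$ at $y_0$. In a cusp coordinate of width one, the metric $2\pi|d\tau|/\sinh(2\pi(y+s))$ has curvature $-1$ and extends over the cusp. Define a metric on $X$ by using this one for $y \geq y_1$, using $\theta\, ds_Y$ for $y \leq y_0$, and using the larger of the two in between. The Ahlfors--Schwarz lemma shows that it is at most $ds_X$. So $ds_X \geq \theta\, ds_Y$ outside the discs $\{y \geq y_1\}$ about the cusps. \\
Step 2: We show that $n_R(x,x') \lesssim \phi(x)\phi(x')$. If $x$ or $x'$ lies in one of these discs, move it to the boundary along a fixed path in the disc. Lift a path of length at most $R$ to the universal cover of $X$. For each lifted disc that it meets in turn, replace the portion between first entry and last exit by an arc of the boundary. Such an arc has $ds_Y$-length at most $1/y_1$.

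The retained arcs have total $ds_Y$-length at most $R/\theta$. An arc joining two distinct lifted discs lifts to a path in $\HH$ joining distinct horoballs, so it has length at least $\log(Ny_1^2)$. Thus only $O(1)$ discs occur. Each of our classes is therefore represented by a path in $\Gamma \backslash \HH$ of length at most $R/\theta + O(1)$. Since $|g^{-1}\gamma g'|_2^2 = 2\cosh \operatorname{dist}(\tau,\gamma\tau')$, Lemma \ref{COUNT} applies for a suitable $R$. \\
Step 3: Consider a geodesic of length at most $R'$ in the universal cover. It contains a point whose unit ball lies within $R'-R+2$ of its initial point and within $R$ of its terminal point. So
\[ n_{R'}(x,x') \ll \int_X n_{R'-R+2}(x,x'')\, n_R(x'',x')\, dx''. \]
Part a) follows, with $\phi_{R'}$ the average of $\phi$ over balls of radius $R'-R+2$ in the universal cover. \\
Step 4: Since $ds_X \leq ds_Y$, Selberg's bound and Rayleigh quotients give $\lambda_1(X) \geq 3/16$. So the operator with kernel $n_{R_1+3}$ has norm $\ll e^{3R_1/4}$ on functions of mean zero. Its matrix coefficient between $n_1(x,\cdot)$ and $n_1(x',\cdot)$ is $\gg n_{R_1+1}(x,x')$. These two functions have integral $O(1)$, and by Step 2 they have $L^2$ norm $O(N)$. Hence $n_{R_1+1} \ll e^{R_1}/N^2 + N^2e^{3R_1/4}$, which gives part b).
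\end{proof}

\subsection{The Potential}
Let $\chi$ be the continuous function that equals $1$ on $[0,R]$, equals $\cosh(R/2)/\cosh(t/2)$ on $[R,R_1]$, is linear on $[R_1,R_1+1]$, and vanishes afterwards. Define $f$ by $f'(t) = \chi(t)/(2\sinh(t/2))$ and $f(R_1+1) = 0$. Near $0$ we have $f(t) = \log\tanh(t/4) + \text{const}$.

Consider a pair of holomorphic maps from a disc to the hyperbolic plane, and let $t$ be the distance between their values. Let $a$ and $b$ be their derivatives, in unit frames parallel along the connecting geodesic. The first and second variation formulas give $|\nabla t|^2 = |a-b|^2$ and
\[ \nabla^2 t = \tfrac{1}{2}\coth(t/2)|a-b|^2 + \tfrac{1}{2}\tanh(t/2)|a+b|^2, \]
where $\nabla^2$ is the Laplacian. So for $t > 0$,
\[ \nabla^2 f(t) = \frac{\chi'(t)}{2\sinh(t/2)}|a-b|^2 + \frac{\chi(t)}{4\cosh(t/2)}|a+b|^2. \]
For $t < R$ this is nonnegative. For $R < t < R_1$ it equals $\chi(t)\operatorname{Re}(a\bar{b})/\cosh(t/2)$, which is $O(e^{R/2-t}|a||b|)$. For $R_1 < t < R_1+1$ it is $O(e^{R/2-R_1}(|a|^2+|b|^2))$.

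Let $C \neq \Delta$ be an irreducible curve on $X \times X$. On its normalization, consider the function $\sum_{\gamma \in \pi_1(X)} f(\operatorname{dist}(x,\gamma x'))$. Its Laplacian has integral zero, and the atoms of its Laplacian have total mass $2\pi(C \cdot \Delta)$. Let $R'$ run over $[R,R_1+1]$ in unit steps. Lemma \ref{PATHS} gives
\[ C \cdot \Delta \lesssim e^{-R/2} \sum_{R'} \int_C \phi_{R'}(x)\phi(x')|a||b| + \frac{e^{R/2}}{N^2}\int_C (|a|^2+|b|^2). \]
We have $\int_C \phi_{R'}(x)^2|a|^2 \leq (C \cdot \mathcal{F})\|\phi_{R'}\|_2^2$, and likewise for the second projection. By Cauchy--Schwarz,
\[ C \cdot \Delta \lesssim N^{2-2\theta/3} (C \cdot \mathcal{F}). \]
Since $\theta < 1$ is arbitrary and $\Delta^2 < 0$, Theorem \ref{NEF} follows. \qed

\section{Proof of the Disjoint Divisors Theorem}
\noindent
Let $I_l$ be the sum of $(x \cdot x')$ over ordered pairs of distinct points of $D_l$. By (\ref{MUMFORD}) and the hypotheses,
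\begin{equation}
\label{IL}
I_l \geq mh/10, \qquad -\sum_{x \in D_l} (x \cdot x) = I_l - (D_l \cdot D_l) \leq I_l + 2rmh.
\end{equation}
In particular $m \geq 2$. Let $t$ be an integer tending to infinity, with all other data fixed. Put
\[ c = 10^{-3}, \qquad n = \lfloor ct/m \rfloor, \qquad u = \lfloor ct/(rm) \rfloor \leq ct, \qquad L = \mathcal{O}(nV\xi) = j^*\mathcal{O}(n). \]
Let $\mathcal{E} = H^0(X \times X, L \boxtimes L)$, over $\OQ$, and let $\mathcal{K} \subset \mathcal{E}$ be the space of sections vanishing on $t\Delta$. At each pair $(x,x')$ of distinct points of the same $D_l$, take the Taylor coefficients of order less than $u$ in each variable. This defines a map
\[ \operatorname{jet} \colon \mathcal{K} \ra \OQ^{R}, \qquad R = ku^2m(m-1). \]
Step 1: We show that $\operatorname{jet}$ is surjective. Let $Z = u\sum_l D_l$, and let $g$ be the genus of $X$. We have $\deg Z \leq ctV/(3m)$, and $\Theta m/V = o(1)$ as $N \ra \infty$. So for large $t$,
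\[ nV - \deg Z - (2g-2) > t\Theta. \]
By Theorem \ref{NEF} and Kodaira vanishing, the twists of $(L \boxtimes L)(-t\Delta)$ by $-Z \times X$, by $-X \times Z$, and by both have no higher cohomology. The Koszul resolution then shows that $\mathcal{K}$ surjects onto the sections of $(L \boxtimes L)(-t\Delta)$ over $Z \times Z$. \\
Step 2: The ring $\bigoplus_n H^0(X,j^*\mathcal{O}(n))$ is a finite module over the homogeneous coordinate ring of the $j$-line. Multiply suitably scaled generators by monomials. We find that $\mathcal{E}$ is spanned by sections of sup norm at most $1$ at finite places and at most $e^{O(n)}$ at infinite places. Constants depending on the generators are absorbed because $n \ra \infty$.

Choose some of these sections that give a basis of $\mathcal{E}/\ker(\operatorname{jet})$, and let $U$ be their span. Then $\operatorname{jet} \colon U \cap \mathcal{K} \ra \OQ^R$ is an isomorphism. In the chosen basis, give $U$ the maximum norm at finite places and the Euclidean norm at infinite places. Sections of norm one satisfy the same sup norm bounds. For a subspace $U'$ with basis $f_1,\ldots,f_s$, put
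\[ h(U') = \sum_v \log \|f_1 \wedge \cdots \wedge f_s\|_v. \]
Then $h(U) = 0$. For a nonzero linear form $\lambda$ on $U'$, we have $h(\ker \lambda) = h(U') + \sum_v \log\|\lambda\|_v$. \\
Step 3: We show that
\begin{equation}
\label{SIEGEL}
h(U \cap \mathcal{K}) \leq O(t^3V\log N).
\end{equation}
Choose $(2n+t)V+1$ points $y$ as in Lemma \ref{POINTS}b). A section $f$ lies in $\mathcal{K}$ if and only if $f(y,\cdot)$ vanishes to order $t$ at $y$ for each of them. Indeed, for $e < t$ the restriction of $(L \boxtimes L)(-e\Delta)$ to $\Delta$ has degree at most $(2n+t)V$.

We impose these $O(t^2V)$ conditions one at a time. Suppose the coefficients of $f(y,\cdot)$ at $y$ of order less than $e$ already vanish. The next coefficient lies in the metrized line $L|_y \otimes L(-ey)|_y$, of degree at most $O(t\log N)$. By Lemma \ref{SCHWARZ}b), its norm at $v$ is at most $e^{nV\kappa_v}\sup\|f\|_v$. By Proposition \ref{KAPPA}, each condition raises the height by at most $O(t \log N)$. This proves (\ref{SIEGEL}). \\
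Step 4: Let $\alpha$ and $\beta$ run over pairs consisting of a point of $\bigcup D_l$ and an integer in $[1,u]$. Write $x_{\alpha}$ for the point, and introduce variables $z_{\alpha},z_{\beta}'$ on $X$. Call $(\alpha,\beta)$ a \textbf{row} if $x_{\alpha}$ and $x_{\beta}$ are distinct points of the same $D_l$. There are $R$ rows. For a basis $f_1,\ldots,f_R$ of $U \cap \mathcal{K}$, put
\[ \Phi = \det\big( f_i(z_{\alpha},z_{\beta}') \big). \]
This is a section of $L^{u(m-1)}$ in each of $2kum$ variables. If $s$ disjoint pairs of rows of a matrix coincide along a divisor, then its determinant vanishes there to order at least $s$. So $\Phi$ vanishes: \\
$\bullet$ to order $u(m-1)$ along $z_{\alpha} = z_{\beta}$ and along $z_{\alpha}' = z_{\beta}'$, if $\alpha \neq \beta$ and $x_{\alpha} = x_{\beta}$; \\
$\bullet$ to order $u(m-2)$ along $z_{\alpha} = z_{\beta}$ and along $z_{\alpha}' = z_{\beta}'$, if $(\alpha,\beta)$ is a row; \\
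$\bullet$ to order $t$ along $z_{\alpha} = z_{\beta}'$, if $(\alpha,\beta)$ is a row, because $f_i \in \mathcal{K}$. \\
Dividing by these divisors gives a section $\Phi_1$ of a metrized line bundle $\mathcal{M}$. Let $\mathbf{x}$ be the point with $z_{\alpha} = z_{\alpha}' = x_{\alpha}$ for all $\alpha$. In local coordinates, division by the divisors of the first kind replaces the entries of the matrix by divided differences. The other divisors do not pass through $\mathbf{x}$. So $\Phi_1(\mathbf{x})$ is a nonzero multiple of the determinant of $\operatorname{jet}$ on $U \cap \mathcal{K}$, and thus $\Phi_1(\mathbf{x}) \neq 0$. \\
Step 5: We bound $\Phi$ at each place using an orthonormal basis of $U \cap \mathcal{K}$. We then apply Lemma \ref{SCHWARZ}b) in one variable at a time, at a total cost of $e^{2RnV\kappa_v}$. The product formula and Proposition \ref{KAPPA} give
\begin{equation}
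\label{LIOUVILLE}
-\deg \mathcal{M}|_{\mathbf{x}} = \sum_v \log\|\Phi_1(\mathbf{x})\|_v \leq h(U \cap \mathcal{K}) + O(Rn\log N) + \log R!.
\end{equation}
On the other hand, the contribution of $D_l$ to $\deg \mathcal{M}|_{\mathbf{x}}$ is
\[ 2u^2(m-1)n\sum_{x \in D_l}(h(x)+O(1)) - u^2(u-1)(m-1)\sum_{x \in D_l}(x \cdot x) - u^3(m-2)I_l - tu^2I_l. \]
The two middle terms nearly cancel. By (\ref{IL}), the total is at most
\[ u^2\big(5nm^2h + 2urm^2h - (t-u)I_l\big) \leq -tu^2mh/20. \]
Now $Rn \leq ktu^2m$ and $h \geq N^{\epsilon}$, while $\log R! = o(t^3)$. So the last two terms of (\ref{LIOUVILLE}) can be absorbed into its left side. By (\ref{SIEGEL}) we get $ktu^2mh \ll t^3V\log N$. Since $u \gg t/(rm)$, this is Theorem \ref{DISJOINT}. \qed

\section{Proof of the Subquadratic Torsion Theorem}

\subsection{Preliminary Reduction}
After an extension of degree at most $12$, we may assume that $E(F)$ has a point of order $4$. Write
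\[ E(F)[\tors] = \langle Q \rangle \times \langle P \rangle \cong \Z/M\Z \times \Z/(N/M)\Z, \qquad M^2 \mid N. \]
Fix $0 < \delta < 1/12$. It suffices to derive a contradiction when $N$ is large and
\[ d = [F:\Q] \leq N^{7/12-\delta}. \]

Choose $P'$ with $MP' = P$. Its image in $E' = E/\langle Q \rangle$ has order $N$. Galois moves $P'$ by elements of $E[M] = \langle Q,(N/M)P' \rangle$. So it acts on the image of $P'$ by scalars congruent to $1$ modulo $N/M$, and $(E',P')$ defines a point $x \in X_{B_0}(F)$. By Proposition \ref{HEIGHT} and (\ref{ISOG}), the point $x$ is not a CM point, and
\begin{equation}
\label{HLOWER}
h := h(x) \gg \frac{N^2}{Md} \geq N^{11/12}.
\end{equation}
The Weil pairing gives $\zeta_M \in F$. So the orbit $D_0$ of $x$ over $\Q(\zeta_M)$ has at most $d/\varphi(M) \lesssim d/M$ points. The curve $X_{B_0}$ has degree $\psi(N)\varphi(N)/(2M) \asymp N^2/M$ over the $j$-line.

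Let $B$ be either $B_0$ or the stabilizer of $D_0$ in $(\Z/N\Z)^{\times}$. Let $D$ be the reduced image of $D_0$ on $X_B$, and let $m$ be its degree. Since $B/B_0$ acts freely on $D_0$, in both cases we have
\[ m \lesssim d/M, \qquad m/V \lesssim d/N^2. \]
Put $\epsilon = \delta/4$ and $\rho = N^{-1/12-\delta/2}$, so that $mN^{4/3+\epsilon}/V \leq \rho \leq N^{-\epsilon}$. Theorem \ref{TRACE} gives $\|D\|^2 \leq \rho mh$, and Lemma \ref{POINTS}a) gives $\|y\|^2 \geq h/8$ for all $y \in D$. By the Manin--Drinfeld theorem, these inequalities are preserved by every automorphism of $X_B$ that preserves the cusps. It remains to find many disjoint translates of $D$.

\subsection{The Case $M \leq N^{5/12}$}
Let $B$ be the stabilizer of $D_0$. The $k = V/\psi(N)$ translates $\langle a \rangle D$ are distinct Galois orbits, hence pairwise disjoint. We have $3km \leq rV$, because $3m \leq \rho N$. Theorem \ref{DISJOINT} gives
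\[ h \lesssim Nmr^2 \leq N + Nm\rho^2 \lesssim N + N^{5/6-\delta}d/M. \]
Both terms on the right are at most $N^{-\delta} \cdot N^2/(Md)$. This contradicts (\ref{HLOWER}).

\subsection{The Case $M > N^{5/12}$}
Let $B = B_0$. Here $m \leq N^{1/6}$. Composing the diamond operators with the maps $\tau \mapsto \tau + a/M$ gives $\varphi(N)/2$ automorphisms of $X_B$. They are induced by elements of $\SL_2(\Q)$, so they preserve the cusps, and no two of them agree at a noncuspidal non-CM point. By (\ref{ISOG}), they change $h$ by $O(\log N)$.

Each translate of $D$ meets at most $m^2$ translates, including itself. So we can choose $k = \lceil \varphi(N)/(2m^2) \rceil$ pairwise disjoint translates. We have $3km \leq V/m \leq rV$, because $V \gg N^{3/2}$. Theorem \ref{DISJOINT} gives
\[ h \lesssim \frac{Vm^3r^2}{N} \ll \frac{N}{M}(m + m^3\rho^2) \ll \frac{N}{M} \cdot N^{1/3}. \]
But (\ref{HLOWER}) gives $h \gg (N/M)N^{5/12}$, which is again a contradiction.

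All implied constants in the argument are effective, so Theorem \ref{MAIN} is proved. \qed

\end{document}
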